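\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\C}{\mathbf C}
\renewcommand{\P}{\mathbf P}
\renewcommand{\O}{\mathcal O}
\newcommand{\R}{\mathcal R}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Pur}{Pur}
\DeclareMathOperator{\Harm}{Harm}
\newcommand{\pt}{\mathrm{pt}}

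\title{The weight-monodromy conjecture implies independence of $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F20 (primary); 11G25, 14C25, 14G20 (secondary)}
\keywords{\'Etale cohomology; bad reduction; weight-monodromy conjecture; motivated cycles; independence of $\ell$}

\begin{document}

\begin{abstract}
We prove that the weight-monodromy conjecture implies the conjecture of Serre and Tate on independence of $\ell$. That is, it implies that an element of the Weil group of a $p$-adic field acts on each $\ell$-adic cohomology group of a smooth projective variety with a rational characteristic polynomial that does not depend on $\ell\neq p$. Independence of $\ell$ follows for Weil--Deligne representations, local factors and conductors. No conjecture on algebraic cycles is assumed. Moreover, the weight-monodromy conjecture for a single prime gives, for each variety, both purity and independence on a set of primes of density $1$. The main input is unconditional: an intersection number of motivated cycles over $\bar\F_p$ either vanishes for every $\ell$, or is nonzero on a set of primes of density $1$.
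\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Let $K$ be a finite extension of $\Q_p$, and let $X$ be a smooth projective $K$-scheme. Each prime $\ell\neq p$ gives a representation $H^i(X_{\bar K},\Q_\ell)$ of the Weil group $W_K$. Its dimension is a Betti number of a complex manifold, so is the same for all $\ell$. The corresponding problem for its character goes back to Serre and Tate \cite[Appendix]{ST}.

\begin{question}\label{Q}
For $\sigma\in W_K$, is the characteristic polynomial of $\sigma$ on $H^i(X_{\bar K},\Q_\ell)$ an element of $\Q[T]$ that is independent of $\ell$?
\end{question}

A positive answer, together with its analogue for the inertia invariants, is part of Serre's conjectures on the bad factors of Hasse--Weil $L$-functions \cite{Ser}. It is known if $X$ has good reduction \cite{WeilI}, and for abelian varieties \cite[exp.~IX]{SGA7}, hence for $i\leq1$. Ochiai \cite{Och} proved that the \emph{alternating sum} over $i$ of the traces is independent of $\ell$, which settles the case of surfaces. T.~Saito \cite{Sai} extended this to $\sigma$ composed with a correspondence. This answers Question \ref{Q} whenever the K\"unneth projectors of $X$ are algebraic. See \cite{CL} for equal characteristic and \cite{IZ} for recent results on hyper-K\"ahler varieties. The question is open for $H^2$ of a threefold.

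The difficulty is the one studied by van Dobben de Bruyn \cite{vDdB} for the Betti numbers of singular or open varieties over $\bar\F_p$. In both problems the cohomology is the $E_2$ page of a spectral sequence whose first differential is a correspondence between smooth projective $\bar\F_p$-schemes, and one does not know its rank. He shows that independence of $\ell$ for the ranks of all correspondences is equivalent to independence of $\ell$ of homological equivalence, which is open.

The other main conjecture on these representations concerns one prime at a time. Call $H^i(X_{\bar K},\Q_\ell)$ \emph{pure} if the $j$-th graded piece of its monodromy filtration has Frobenius weight $i+j$ for all $j$. Deligne's weight-monodromy conjecture says that this always holds. Known cases include curves and surfaces \cite{SGA7,RZ,dJ}, $p$-adically uniformised varieties \cite{Ito}, and complete intersections in toric varieties \cite{Sch}. In contrast to the case of good reduction, purity does not prevent cancellation in the alternating sum: for a Tate curve all three groups are pure, and the alternating sum of the characters is zero. Saito's conditional proof of Serre's conjecture on local factors \cite[Introduction]{Sai} accordingly assumes both purity and the K\"unneth standard conjecture.

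We show that the hypothesis on algebraic cycles can be dropped, and that purity at one prime already has consequences at almost all others.

\begin{thm}\label{Thm main}
Fix $p$ and $n\geq1$. Let $\Sigma$ be the set of primes $\ell\neq p$ for which the weight-monodromy conjecture holds for smooth projective schemes of dimension $\leq n$ over all finite extensions of $\Q_p$, and suppose $\Sigma\neq\varnothing$. Let $X$ be a smooth projective $K$-scheme, and assume that $\dim X\leq n$ or $i<n$. Then there is a set of primes $\Sigma_X\supseteq\Sigma$ of density $1$ with the following properties.
\begin{enumerate}
\item For every $\ell\in\Sigma_X$, the representation $H^i(X_{\bar K},\Q_\ell)$ is pure.
\item For every $\sigma\in W_K$, the characteristic polynomial of $\sigma$ on $H^i(X_{\bar K},\Q_\ell)$ lies in $\Q[T]$ and is independent of $\ell\in\Sigma_X$.
\item The complex Frobenius-semisimple Weil--Deligne representation attached to $H^i(X_{\bar K},\Q_\ell)$ is independent of $\ell\in\Sigma_X$ and of the embedding $\Q_\ell\to\C$. In particular so are the conductor and the local factor
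\[
\det\big(1-T\operatorname{Frob}\ \big|\ H^i(X_{\bar K},\Q_\ell)^{I_K}\big),
\]
and the latter lies in $\Z[T]$.
\end{enumerate}
\end{thm}

Thus the weight-monodromy conjecture implies a positive answer to Question \ref{Q} for all $X$, all $i$ and all $\ell\neq p$. For a given $X$ the proof uses purity of at most $n$ schemes, namely a semistable alteration and a flag of linear sections of it. In the first open dimension this gives a statement about a single variety.

\begin{thm}\label{Thm threefold}
Let $X$ be a threefold over $K$ with a projective strictly semistable model. Then the set of primes $\ell\neq p$ for which $X$ satisfies the weight-monodromy conjecture is empty or has density $1$, and conclusions {\rm(2)} and {\rm(3)} of Theorem \ref{Thm main} hold on this set for all $i$.
\end{thm}

Under the same purity hypotheses we also answer the question of \cite{vDdB} for the special fibre of a semistable model; see Corollary \ref{Cor special fibre}. We do not answer that question for arbitrary varieties, we do not prove the weight-monodromy conjecture, and we do not treat $\ell=p$. One expects purity at one prime to imply purity at \emph{every} prime \cite[Remark~5.7]{PZ}, whereas our method leaves an exceptional set of density $0$.

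The proof starts from the $E_1$ page of the Rapoport--Zink spectral sequence. As in Hodge theory \cite{MSa,GN}, it carries an action of $\sltwo\times\sltwo$ and a Laplacian $\Delta$. Over $\C$, positivity shows that $\ker\Delta$ computes the $E_2$ page, and purity follows. We prove a converse that needs no positivity: purity of the generic fibre and of its linear sections forces the generalised kernel of $\Delta$ to compute the $E_2$ page. Purity thereby becomes the nonvanishing of one coefficient of the characteristic polynomial of $\Delta$, and the traces on $E_2$ become quotients of traces on $E_1$.

These traces are not intersection numbers of algebraic cycles, because $\Delta$ involves the dual Lefschetz operators $\Lambda$ of the strata of the special fibre, which are not known to be algebraic. They are intersection numbers of motivated cycles in the sense of Andr\'e \cite{And}, computed for all $\ell$ at once. We call such families \emph{motivated numbers} (Definition \ref{Def motivated}). Different primes are compared through the following unconditional result.

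\begin{thm}\label{Thm density}
Let $y=(y_\ell)_{\ell\neq p}$ be a motivated number over $\bar\F_p$. If $y_\ell\neq0$ for one prime $\ell$, then $y_\ell\neq0$ for a set of primes of density $1$.
\end{thm}

To prove it, we write $y=c-c'$ in such a way that $1-tc$ and $1-tc'$ are, up to rational factors, quotients of discriminants of vanishing cohomology groups, for all rational $t$ in some interval. The spinor norm of a Frobenius element shows that such a discriminant is represented modulo squares by one rational number for all $\ell$. A prime with $y_\ell=0$ then has to split in infinitely many quadratic fields.

\subsection*{Outline of the paper}
Section \ref{Sec motivated} introduces motivated numbers, and Section \ref{Sec semistable} recalls the weight spectral sequence and its Laplacian. In Section \ref{Sec independence} we state the main result for semistable schemes (Theorem \ref{Thm equivalent}) and deduce Theorems \ref{Thm main} and \ref{Thm threefold} from it. Its proof occupies the last three sections. Section \ref{Sec harmonic} works with one prime at a time, Section \ref{Sec density} proves Theorem \ref{Thm density}, and Section \ref{Sec traces} combines the two.

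\subsection*{Notation and conventions}
The letter $\ell$ always denotes a prime different from $p$, and density means natural density. We fix a generator of $\Z_\ell(1)$ for each $\ell$, and omit Tate twists unless a Galois action is involved. Cycles have rational coefficients, and a cycle or line bundle is denoted by the same letter as its cohomology class. A \emph{polarised variety} $(X,L)$ is a smooth connected projective $\bar\F_p$-scheme with a very ample line bundle. Products carry the sum of the polarisations. We write $H^i(X)$ for $H^i(X,\Q_\ell)$ when $X$ is an $\bar\F_p$-scheme. The weak and hard Lefschetz theorems \cite[\S4.1]{WeilII} are used freely.

An operator $N$ of weight $2$ on a graded vector space $V=\bigoplus V_s$ \emph{satisfies hard Lefschetz} if $N^s\colon V_{-s}\to V_s$ is bijective for all $s\geq0$. The \emph{discriminant} of a nondegenerate symmetric bilinear form is its Gram determinant modulo squares.

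\numberwithin{equation}{section}

\section{Lefschetz operators and motivated numbers}\label{Sec motivated}
In this section the base field is $\bar\F_p$. The formalism is that of Andr\'e \cite[\S\S1--2]{And}. We include the proofs because we need formulas that are uniform in $\ell$.

An \emph{algebraic operator} is a family of maps $H^*(X,\Q_\ell)\to H^*(Y,\Q_\ell)$ induced for all $\ell$ by one cycle on $X\times Y$. By Katz--Messing \cite{KM}, the K\"unneth projectors are algebraic operators, and the trace of an algebraic operator on $H^i(X)$ is a rational number independent of $\ell$.

Let $(X,L)$ be a polarised variety of dimension $n$. Then $L$ extends to an action of $\sltwo$ on $H^*(X)$ with $[L,\Lambda]=i-n$ on $H^i(X)$. A class is \emph{primitive} if it is killed by $\Lambda$. The Weyl element $w=\exp(L)\exp(-\Lambda)\exp(L)$ is given by
\begin{equation}\label{Eq w}
w\left(\frac{L^jx}{j!}\right)=(-1)^j\frac{L^{m-j}x}{(m-j)!}\qquad(x\in H^{n-m}(X)\text{ primitive},\ 0\leq j\leq m).
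\end{equation}
We have $w^2=(-1)^{i-n}$ on $H^i(X)$, as well as $\Lambda=-wLw^{-1}$ and $w_{X\times Y}=w_X\otimes w_Y$.

\begin{Def}\label{Def motivated}
Let $\R\subseteq\prod_\ell\Q_\ell$ be the $\Q$-span of the families $\int_X\alpha\cdot w\beta$, where $(X,L)$ is a polarised variety and $\alpha,\beta$ are cycles on $X$. Its elements are called \emph{motivated numbers}. Taking products of varieties shows that $\R$ is a $\Q$-subalgebra. A \emph{motivated operator} is a $\Q$-linear combination of compositions of algebraic operators and operators $\Lambda$ of polarised varieties.
\end{Def}

\begin{Lemma}\label{Lem trace}
Let $u$ be an endomorphism of a finite sum $\bigoplus_jH^{i_j}(X_j)$ whose matrix entries are motivated operators. Then the trace of $u$ and the coefficients of its characteristic polynomial lie in $\R$.
\end{Lemma}

\begin{proof}
By Newton's identities it suffices to treat the trace. By the formulas for $\Lambda$ and $w^2$, we may assume that $u=w_1\gamma_1\cdots w_r\gamma_r$, where $w_j$ is the Weyl element of a polarised variety $X_j$, and $\gamma_j$ is a homogeneous algebraic operator that vanishes outside one degree. The trace of $u$ is the trace of $\bigotimes_j w_j\gamma_j$ composed with a cyclic permutation of the factors. Hence it equals $\pm\tr(w\gamma)$ for an algebraic operator $\gamma$ on $X=\prod X_j$ that vanishes outside one degree. By the Lefschetz trace formula,
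\[
\tr(w\gamma)=\pm\int_{X\times X}\Gamma_{\id}\cdot(1\otimes w)\gamma ,
\]
where $\Gamma_{\id}$ is the diagonal. Since $w\otimes w$ is the Weyl element of $X\times X$, it remains to write the identity of $H^*(X)$ as a sum of operators $\gamma'w\gamma''$ with $\gamma',\gamma''$ algebraic.

Fix $i$, and consider the operators $L^bwL^a$ on $H^i(X)$, where $a,b\geq0$ and $a-b=\dim X-i$. On the part of $H^i(X)$ lying in the $\sltwo$-isotypic component of highest weight $m$, such an operator acts by a rational scalar depending only on $a$, $b$ and $m$. This scalar is zero if $m<a+b$ and nonzero if $m=a+b$. By triangularity, the identity of $H^i(X)$ is a rational linear combination of these operators. Composing with the K\"unneth projectors and summing over $i$ finishes the proof.
\end{proof}

\begin{Def}
Let $\beta$ be a $k$-dimensional cycle on a polarised variety $(X,L)$ of dimension $n>2k$. Write $\beta=L^{n-2k}(\beta_0+L\beta_1)$ with $\beta_0\in H^{2k}(X)$ primitive, and put
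\[
Q(\beta)=\int_X\beta\cdot\beta_0=\int_XL^{n-2k}\beta_0^2\ \in\ \prod_\ell\Q_\ell .
\]
This is a quadratic form, with associated symmetric bilinear form $Q(\alpha,\beta)=\int_X\alpha\cdot\beta_0$. If $k\geq1$, then $L^{n-k}$ lies in its radical.
\end{Def}

\begin{Lemma}\label{Lem normal form}
Every $y\in\R$ has the form $Q(\alpha)-Q(\beta)$, where $\alpha$ and $\beta$ are $k$-dimensional cycles on one polarised variety of dimension $n$, and $1\leq k<n/2$.
\end{Lemma}

\begin{proof}
For homogeneous cycles, $\int\alpha\cdot w\beta$ vanishes unless $\dim\alpha=\dim\beta$. By \eqref{Eq w} it is a nonzero rational number if $\alpha=\beta$ is a point, or a linear subspace of a projective space.

Write $y=\sum_j\int_{X_j}\alpha_j\cdot w\beta_j$ with homogeneous cycles. Multiplying $X_j$ by a projective space and $\alpha_j,\beta_j$ by a linear subspace, and rescaling, we may assume that all these cycles have the same dimension $k\geq1$. On $X=\prod X_j$, take $\alpha=\sum\alpha_j\times\pt$ and $\beta=\sum r_j\,\beta_j\times\pt$. The cross terms vanish because $k\geq1$, so $y=\int_X\alpha\cdot w\beta$ for suitable $r_j\in\Q$.

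Choose $M>2k$, and consider on $X\times\P^M$ the $k$-dimensional cycles
\[
\alpha'=\alpha\times\pt,\qquad\beta'=\sum_{j=0}^k(-1)^j\,L^j\beta\times\P^j .
\]
Only the term $j=0$ contributes to $\int\alpha'\cdot w\beta'$, which is therefore a nonzero rational multiple of $y$. The product of $\beta'$ with the polarisation telescopes to zero, so $w\beta'$ is a nonzero rational multiple of $\beta'_0$ by \eqref{Eq w}. After rescaling $\alpha'$ we get
\[
y=Q(\alpha',\beta')=Q\big(\tfrac12(\alpha'+\beta')\big)-Q\big(\tfrac12(\alpha'-\beta')\big).\qedhere
\]
\end{proof}

\section{Semistable schemes and weight complexes}\label{Sec semistable}
By a \emph{semistable scheme} we mean a closed subscheme $\X$ of a projective space over $\O_K$ that is strictly semistable of pure relative dimension $n\geq1$. We write $X$ for its generic fibre and $L$ for the hyperplane class. Let $D^{(r)}$ be the disjoint union of the $(r+1)$-fold intersections of components of the geometric special fibre. It is smooth and projective of pure dimension $n-r$ over $\bar\F_p$.

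We use the following properties of the weight spectral sequence of Rapoport and Zink \cite{RZ}, \cite[\S2]{Sai}:
\begin{equation}\label{Eq RZ}
E_1^{s,t}=\bigoplus_{j\geq\max(0,-s)}H^{t-2j}\big(D^{(s+2j)}\big)(-j)\ \Longrightarrow\ H^{s+t}(X_{\bar K},\Q_\ell).
\end{equation}
Its differential $d=d_1$ is a signed sum of restriction and Gysin maps, with signs independent of $\ell$. It degenerates at $E_2$, and $E_2^{s,t}$ is the part of Frobenius weight $t$ of the abutment. The monodromy operator is induced by a map $N\colon E_1^{s,t}\to E_1^{s+2,t-2}$ commuting with $d$, which is the identity on the summands common to both sides and zero on the others. Cup product with $L$ acts on the spectral sequence, through the Lefschetz operators of the $D^{(r)}$ on the $E_1$ page.

\begin{Def}
The \emph{weight complex} $C=C(\X)$ is given by $C^i=\bigoplus_{s+t=i}E_1^{s,t}$ with differential $d$. An element of $E_1^{s,t}$ has \emph{degree} $i=s+t$, \emph{$L$-weight} $i-n$, and \emph{$N$-weight} $s$. We write $H(C)$ for the cohomology of $C$.
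\end{Def}

Grouping the summands by strata gives
\begin{equation}\label{Eq C}
C^i=\bigoplus_{r\geq0}H^{i-r}\big(D^{(r)}\big)\otimes_\Q M_r,
\end{equation}
where $M_r$ is the irreducible representation of $\sltwo$ of dimension $r+1$ over $\Q$, with raising operator $N$. Thus $C$ carries two commuting actions of $\sltwo$, generated by $(L,\Lambda)$ and by $(N,\Lambda_N)$. The differential commutes with $L$ and $N$, and raises both weights by $1$.

\begin{Rmk}\label{Rmk HL}
The operator $L$ satisfies hard Lefschetz on $H(C)$, since the hard Lefschetz isomorphisms of $X$ respect Frobenius weights up to a Tate twist. The operator $N$ satisfies hard Lefschetz on $H(C)$ if and only if $H^i(X_{\bar K},\Q_\ell)$ is pure for all $i$.
\end{Rmk}

\begin{Def}
A \emph{flag} of $\X$ is a chain $\X_1\subseteq\ldots\subseteq\X_n=\X$ in which $\X_{j-1}$ is cut out of $\X_j$ by a hyperplane whose reduction is transversal to all strata $D^{(r)}$ of $\X_j$. Each $\X_j$ is a semistable scheme of relative dimension $j$, and its strata are linear sections of those of $\X$. By Bertini's theorem, flags exist after a finite unramified extension of $K$; cf.\ \cite[\S1]{JS}.
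\end{Def}

\begin{Lemma}\label{Lem restriction}
The restriction $C(\X)\to C(\X_j)$ commutes with $d$, $N$ and $\Lambda_N$. It is bijective in degrees $<j$ and injective in degree $j$. In degree $j+1$ it vanishes on the kernel of $L^{n-j}$.
\end{Lemma}

\begin{proof}
Restriction commutes with the Gysin maps by transversality, and acts only on the first factors in \eqref{Eq C}. This gives the first statement, and the second is the weak Lefschetz theorem for the strata. For the third, let $\iota\colon D'\to D^{(r)}$ be the corresponding stratum of $\X_j$, which has dimension $j-r$ if it is nonempty. Then $\iota_*\iota^*=L^{n-j}$, and $\iota_*$ is injective on $H^{j-r+1}(D')$ by weak Lefschetz and Poincar\'e duality.
\end{proof}

\begin{Def}
Define operators on $C$ by
\[
d^c=[\Lambda,d],\qquad\delta=[\Lambda_N,d],\qquad d^*=[\Lambda,\delta],\qquad\Delta=dd^*+d^*d.
\]
They have degrees $-1$, $1$, $-1$ and $0$. Write $C=C_0\oplus C_1$ for the decomposition in which $\Delta$ is nilpotent on $C_0$ and invertible on $C_1$.
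\end{Def}

Let $w$ and $w_N$ be the Weyl elements of the two actions. Then $w$ exchanges $C^i$ and $C^{2n-i}$, while $w_N$ preserves $C^i$. For either action, $d$ is a highest weight vector of weight $1$ in the endomorphism algebra of $C$, or zero. It follows that
\begin{equation}\label{Eq conjugates}
d^c=-wdw^{-1},\qquad\delta=-w_Ndw_N^{-1},\qquad d^*=-w\delta w^{-1}.
\end{equation}

\begin{Lemma}\label{Lem Laplacian}
The operator $\Delta$ commutes with $d$ and with both actions of $\sltwo$. Hence $C_0$ and $C_1$ are stable under all the operators above. Moreover, $C_1$ is acyclic.
\end{Lemma}

\begin{proof}
From $d^2=0$ we get $[d,\Delta]=0$, and also $dd^c+d^cd=0$ and $d\delta+\delta d=0$ by taking brackets with $\Lambda$ and $\Lambda_N$. Since $[L,d^*]=\delta$ and $[N,d^*]=d^c$, it follows that $\Delta$ commutes with $L$ and $N$. It has weight $0$ for both actions, so it is invariant under both. Finally, on $C_1$ it is both invertible and null-homotopic.
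\end{proof}

An \emph{algebraic endomorphism} of $C$ is a family of endomorphisms of the complexes $C$, indexed by $\ell$, whose matrix entries in \eqref{Eq RZ} are algebraic operators. Let $W_K^+\subseteq W_K$ be the set of elements that induce a nonnegative power of geometric Frobenius on the residue field.

\begin{Thm}[T.~Saito {\cite[Proposition~2.20 and \S3]{Sai}}]\label{Thm Saito}
Let $K'/K$ be a finite Galois extension, let $\Y$ be a semistable scheme over $\O_{K'}$, and let $\sigma\in W_K^+$. Let $\Gamma$ be a correspondence of degree $0$ from the conjugate $Y^\sigma$ to $Y$. Then the composition
\[
H^*(Y_{\bar K},\Q_\ell)\xrightarrow{\ \sigma_*\ }H^*(Y^\sigma_{\bar K},\Q_\ell)\xrightarrow{\ \Gamma\ }H^*(Y_{\bar K},\Q_\ell)
\]
comes from an endomorphism of the spectral sequence \eqref{Eq RZ} that is an algebraic endomorphism of $C(\Y)$ on the $E_1$ page.
\end{Thm}

Here $\Gamma$ acts on the $E_1$ page by cycles independent of $\ell$, and $\sigma_*$ acts on each summand by a power of $p$ times pullback along a power of the relative Frobenius.

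\section{Purity and independence of $\ell$}\label{Sec independence}
Let $\X$ be a semistable scheme, and let $b$ be the sum of the Betti numbers of $X$. This number is independent of $\ell$ because $K$ has characteristic $0$. By Lemma \ref{Lem Laplacian} we have
\begin{equation}\label{Eq b}
b=\dim H(C_0)\leq\dim C_0
\end{equation}
for every $\ell$. The entries of $\Delta$ are motivated operators, so Lemma \ref{Lem trace} gives
\begin{equation}\label{Eq g}
\det(T-\Delta\mid C)=T^b\,g(T)\qquad\text{with }g\in\R[T].
\end{equation}

\begin{Def}
Put $a(\X)=g(0)\in\R$. For a prime $\ell$, consider the following statements.
\begin{itemize}
\item $\Pur_\ell(X)$: the representation $H^i(X_{\bar K},\Q_\ell)$ is pure for every $i$.
\item $\Harm_\ell(\X)$: the differential of the $\ell$-adic weight complex vanishes on $C_0$.
\end{itemize}
\end{Def}

\begin{Thm}\label{Thm equivalent}
Let $\X$ be a semistable scheme with a flag $\X_1\subseteq\ldots\subseteq\X_n$. For each prime $\ell$, the following are equivalent:
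\begin{enumerate}
\item $\Pur_\ell(X_j)$ holds for $j=1,\ldots,n$;
\item $\Harm_\ell(\X_j)$ holds for $j=1,\ldots,n$;
\item $a(\X_j)_\ell\neq0$ for $j=1,\ldots,n$.
\end{enumerate}
The set $\Sigma(\X_\bullet)$ of primes satisfying these conditions is empty or has density $1$. If $u$ is an algebraic endomorphism of $C(\X)$, then its trace on $H^i(C)$ is a rational number independent of $\ell\in\Sigma(\X_\bullet)$, for every $i$.
\end{Thm}

Conditions (2) and (3) both say that \eqref{Eq b} is an equality for every $\X_j$. If $\Harm_\ell(\X)$ holds, then $H(C)=C_0$ is a representation of $(N,\Lambda_N)$, so (2) implies (1) by Remark \ref{Rmk HL}. The implication $(1)\Rightarrow(2)$ is Theorem \ref{Thm harmonic}, applied to each $\X_j$. The density statement then follows from (3) and Theorem \ref{Thm density}, and the statement on traces from Theorem \ref{Thm traces}. Granting these results, we deduce the first two theorems of the introduction.

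\begin{proof}[Proof of Theorem \ref{Thm main}]
We may assume that $X$ has pure positive dimension. If $\dim X>n$, then $i<n$, and weak Lefschetz allows us to replace $X$ by a smooth linear section of dimension $n$ defined over $K$. So we may assume $\dim X\leq n$.

By de Jong's theorem \cite[Theorem~6.5]{dJ}, in the form used in \cite[\S3]{Sai}, there are a finite Galois extension $K'/K$, a semistable scheme $\Y$ over $\O_{K'}$, and a generically finite surjection $f\colon Y\to X_{K'}$. After an unramified extension of $K'$ we can choose a flag of $\Y$. Put $\Sigma_X=\Sigma(\Y_\bullet)$. It contains $\Sigma$, so it has density $1$.

Dividing $f_*$ by the degree of $f$ over each component gives a correspondence $\phi$ with $\phi f^*=\id$. Thus $H^i(X_{\bar K},\Q_\ell)$ is a direct summand of $H^i(Y_{\bar K},\Q_\ell)$ as a representation of $W_{K'}$. Purity is insensitive to finite extensions, so (1) follows. For $\sigma\in W_K^+$ we have
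\[
\tr\big(\sigma\mid H^i(X_{\bar K},\Q_\ell)\big)=\tr\big(f^*\phi^\sigma\sigma_*\mid H^i(Y_{\bar K},\Q_\ell)\big).
\]
By Theorems \ref{Thm Saito} and \ref{Thm equivalent}, this is rational and independent of $\ell\in\Sigma_X$. Applying this to the powers of $\sigma$ proves (2) for $\sigma\in W_K^+$, and the remaining elements of $W_K$ are inverses of these.

A pure Frobenius-semisimple Weil--Deligne representation is determined up to isomorphism by its character \cite[Lemma~1.4]{TY}, so (1) and (2) give the independence in (3). The local factor is then fixed by all automorphisms of $\C$. Its reciprocal roots are algebraic integers by \eqref{Eq RZ} for $\Y$, so it lies in $\Z[T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm threefold}]
In the preceding proof, take for $\Y$ an unramified base change of the given model. Since $\Pur_\ell(Y_1)$ and $\Pur_\ell(Y_2)$ hold for all $\ell$ \cite{RZ}, the set $\Sigma(\Y_\bullet)$ consists exactly of the primes for which $\Pur_\ell(X)$ holds.
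\end{proof}

\section{Purity and harmonic classes}\label{Sec harmonic}
In this section the prime $\ell$ is fixed. We begin with a finite-dimensional form of the symplectic $d\delta$-lemma of Merkulov \cite{Mer} and Guillemin, in which the monodromy operator plays the role of the symplectic form.

\begin{Lemma}\label{Lem ddelta}
Let $C$ be a finite-dimensional representation of $\sltwo=\langle N,\Lambda_N\rangle$ in characteristic $0$. Let $d$ be an operator of weight $1$ with $d^2=0$ and $[N,d]=0$, and put $\delta=[\Lambda_N,d]$. Then $C$ is a module over the exterior algebra $A$ on $d$ and $\delta$. If $N$ satisfies hard Lefschetz on $H(C)$, there is a subrepresentation $U\subseteq C$ such that $A\otimes U\to C$ is injective and its image contains $\im d$. In particular,
\[
\im d\cap\ker\delta=\im d\delta .
\]
\end{Lemma}

\begin{proof}
We have $[N,\delta]=d$ and $[\Lambda_N,\delta]=0$. Bracketing $d^2=0$ with $\Lambda_N$ once and twice gives $d\delta+\delta d=0$ and $\delta^2=0$. It follows that $d\delta$ commutes with $\sltwo$. Let $U$ be a subrepresentation complementary to $\ker d\delta$. The map $A\otimes U\to C$ is injective on the socle $d\delta\otimes U$, hence injective. Its image $F$ is stable under $\sltwo$ and acyclic for $d$. So $\bar C=C/F$ has the same cohomology as $C$, and $d\delta=0$ on $\bar C$.

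The subrepresentation $P=d\bar C+\delta\bar C$ is killed by $d$. Choose a complementary subrepresentation $P'$. Then
\[
H(\bar C)=\ker(d\colon P'\to P)\oplus\coker(d\colon P'\to P),
\]
compatibly with the grading and with $N$. Thus $N$ satisfies hard Lefschetz on this kernel and cokernel, as it does on $P$ and $P'$. The graded dimensions of $P'/\ker(d|_{P'})$ and of $dP'$ are therefore both symmetric about $0$. They differ by a shift by $1$, so they vanish. Hence $d=0$ on $\bar C$, that is, $\im d\subseteq F$. An element of $\im d\cap\ker\delta$ is then an element of $F$ killed by $d$ and $\delta$, so it lies in $d\delta U$.
\end{proof}

\begin{Thm}\label{Thm harmonic}
Let $\X$ be a semistable scheme with a flag. If $\Pur_\ell(X_j)$ holds for $j=1,\ldots,n$, then $\Harm_\ell(\X)$ holds.
\end{Thm}

\begin{proof}
Let $r_i$ be the rank of $d\colon C_0^i\to C_0^{i+1}$. We have
\[
\dim H^i(C)=\dim C_0^i-r_i-r_{i-1},
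\]
and $L$ satisfies hard Lefschetz on both $H(C)$ and $C_0$. Hence $r_i+r_{i-1}=r_{2n-i}+r_{2n-i-1}$, and $r_i=r_{2n-1-i}$ by induction on $i$. It therefore suffices to prove that $r_{i-1}=0$ implies $r_i=0$ for $0\leq i\leq n-1$.

Assume $r_{i-1}=0$, and put $m=n-i\geq1$. Then also $r_{2n-i}=0$, so \eqref{Eq conjugates} shows that $d$ and $\delta$ vanish on $C_0^{i-1}$, and that $d^c$ and $d^*$ vanish on $C_0^i$. Proceeding by induction on $i$, we may also assume $r_{i-2}=0$, so that $d$ vanishes on $LC_0^{i-2}$. It remains to show that $d$ vanishes on $P=C_0^i\cap\ker\Lambda$. Note that $\Delta$ preserves $P$.

For $x\in P$ we have
\[
\Lambda\delta dx=d^*dx+\delta d^cx+\delta d\Lambda x=\Delta x,
\]
while $\Lambda L\Delta x=m\Delta x$. So $\delta dx-\frac1mL\Delta x$ is killed by $\Lambda$ and has $L$-weight $2-m$. It is therefore killed by $L^{m-1}$ (for $m=1$, it is zero). This gives
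\begin{equation}\label{Eq key}
L^m\Delta x=m\,L^{m-1}\delta dx\qquad(x\in P).
\end{equation}

\emph{Step 1: if $x\in P$ and $\Delta x=0$, then $dx=0$.} Take $j=i+1$, so that $m-1=n-j$. By \eqref{Eq key} and Lemma \ref{Lem restriction}, the restriction of $\delta dx$ to $\X_j$ vanishes. The hypothesis $\Pur_\ell(X_j)$ allows us to apply Lemma \ref{Lem ddelta} to $C(\X_j)$. We find that the restriction of $dx$ equals $d\delta z$ for some $z\in C^{i-1}(\X_j)=C^{i-1}(\X)$. Restriction is injective in degree $j$, so $dx=d\delta z$ in $C(\X)$. Projecting to $C_0$, we may take $z\in C_0^{i-1}$. Then $\delta z=0$, so $dx=0$.

\emph{Step 2: if $x\in P$ and $\Delta^2x=0$, then $\Delta x=0$.} By Step 1, $\Delta x$ is a cocycle. By \eqref{Eq key}, the element $L^m\Delta x=-m\,dL^{m-1}\delta x$ is a coboundary. Hard Lefschetz for $L$ on $H(C)$ shows that $\Delta x$ is a coboundary. It lies in $C_0$, so it lies in $dC_0^{i-1}=0$.

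Since $\Delta$ is nilpotent on $P$, Step 2 shows that it vanishes on $P$. By Step 1, so does $d$.
\end{proof}

\section{Discriminants and densities}\label{Sec density}
We return to the base field $\bar\F_p$ and prove Theorem \ref{Thm density}.

\begin{Def}
A family $(y_\ell)\in\prod_\ell\Q_\ell$ is \emph{coherent} if there is an $r\in\Q^\times$ such that $y_\ell\in r\,\Q_\ell^{\times2}$ for all $\ell$. Coherent families form a group under multiplication.
\end{Def}

P\'al \cite[Corollary~1.10]{Pal} has shown that the discriminant of the full middle cohomology of an even-dimensional variety is coherent. We need a similar statement for vanishing cohomology, and we prove it directly. The idea of separating off the vanishing cohomology by a well-chosen Frobenius element goes back to Deligne \cite[\S4.5]{WeilII}.

Let $(W,\omega)$ be a polarised variety of dimension $2k+1\geq3$. For a smooth $S\in|\omega|$, let $V(S)$ be the orthogonal complement of $H^{2k}(W)(k)$ in $H^{2k}(S)(k)$. By hard Lefschetz, the intersection form on $V(S)$ is nondegenerate, and $H^{2k}(S)(k)=H^{2k}(W)(k)\oplus V(S)$.

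\begin{Lemma}\label{Lem pencil}
If $|\omega|$ contains a Lefschetz pencil, then the discriminant of $V(S)$ is coherent.
\end{Lemma}

\begin{proof}
The spaces $V(S)$ form a lisse sheaf with a bilinear form on the connected variety of smooth members of $|\omega|$, so the choice of $S$ does not matter. Descend $W$ and the pencil to a finite field $\F_q$ such that the locus $U\subseteq\P^1$ of smooth members has a rational point $x_0$, and let $V$ be the stalk at $x_0$.

By Picard--Lefschetz theory \cite[exp.~XV, XVIII]{SGA7}, \cite[\S\S4.2--4.3]{WeilII}, the geometric monodromy group $G\subseteq O(V)$ has no nonzero invariants on $V$, and is topologically generated by reflections in vanishing cycles $\varepsilon$ with $(\varepsilon,\varepsilon)=2(-1)^k$. This includes the case $p=2$. As $\dim V$ is independent of $\ell$, we may rescale the form so that $(\varepsilon,\varepsilon)=1$.

Let $\theta\colon O(V)\to\Q_\ell^\times/\Q_\ell^{\times2}$ be the spinor norm, which sends the reflection in $v$ to $(v,v)$. Zassenhaus' formula \cite{Zas} says that $\theta(\gamma)=\det\frac{1+\gamma}2$ whenever this determinant is nonzero. In particular $\theta$ is continuous, so it is trivial on $G$. If $x$ is a closed point of $U_{\F_{q^2}}$, then its Frobenius $F_x$ is the product of an element of $G$ and an even power of $F_{x_0}$, so $\theta(F_x)=1$. Since $\theta(-1)=\disc V$, applying the formula to $\gamma=-F_x$ gives
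\begin{equation}\label{Eq disc}
\disc V=\det\Big(\frac{1-F_x}2\ \Big|\ V\Big)\quad\text{in }\Q_\ell^\times/\Q_\ell^{\times2},
\end{equation}
provided the determinant is nonzero. The characteristic polynomial of $F_x$ on $V$ is the quotient of those on $H^{2k}(S_x)(k)$ and on $H^{2k}(W)(k)$. So the determinant in \eqref{Eq disc} is a rational number independent of $\ell$ \cite{WeilI}.

It remains to find an $x$ for which it is nonzero, and for this we may fix $\ell$. Since $V^G=0$, there is a basis $\varepsilon_1,\ldots,\varepsilon_r$ of $V$ whose reflections $s_1,\ldots,s_r$ lie in $G$. If $s_1\cdots s_rv=v$, then $s_1v-v=s_2\cdots s_rv-v$ is both a multiple of $\varepsilon_1$ and a combination of $\varepsilon_2,\ldots,\varepsilon_r$. Thus $(v,\varepsilon_1)=0$ and $s_2\cdots s_rv=v$, and repeating the argument gives $v=0$. Hence the elements of $\pi_1(U_{\F_{q^2}})$ without eigenvalue $1$ on $V$ form a nonempty open subset that is stable under conjugation. By Chebotarev's theorem it contains a Frobenius element.
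\end{proof}

The next lemma is a version of Kleiman's smoothing theorem \cite[\S5]{Kle}. We include a proof since connectedness is essential for us.

\begin{Lemma}\label{Lem smoothing}
Let $\alpha$ be a $k$-dimensional cycle on a polarised variety $(X,L)$ of dimension $n$, with $1\leq k<n/2$. Then there is a smooth connected subvariety $Z\subseteq X$ of class $r\alpha+r'L^{n-k}$, with $r\in\Q^\times$ and $r'\in\Q$.
\end{Lemma}

\begin{proof}
Put $c=n-k$. Some positive multiple of $\alpha$ equals $\ch(E_1)-\ch(E_2)$ for vector bundles $E_1$ and $E_2$. Let $E_3$ be the kernel of a surjection $\O(-jL)^{\oplus e}\to E_2$ with $e\geq c$. Let $E$ be a twist of $E_1\oplus E_3$ by a power of $L$ such that $E(-L)$ is globally generated. Then $E$ has rank $e$, its Chern character is a polynomial in $L$ in codimensions $<c$, and $c_c(E)=r\alpha+r'L^c$ with $r\neq0$.

A general map $\O^{e-c+1}\to E$ has a kernel of dimension $\geq2$ only in codimension $2(c+1)>n$, hence nowhere. Its degeneracy scheme $Z$ is therefore isomorphic to the zero scheme of the corresponding general section of $\mathcal E=E\boxtimes\O(1)$ on $M=X\times\P^{e-c}$. The sections of $\mathcal E$ generate its first jets, so $Z$ is smooth of dimension $k$ or empty, and its class is $c_c(E)$.

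The section of $\mathcal E$ defines an ample divisor in the bundle of one-dimensional quotients of $\mathcal E$. The complement of this divisor is affine, and is an affine space bundle of relative dimension $e-1$ over $M\setminus Z$. By Artin vanishing and duality, $H^j_c(M\setminus Z)=0$ for $j\leq\dim M-e=k$. As $k\geq1$, we get $H^0(Z)=H^0(M)$.
\end{proof}

\begin{Thm}\label{Thm coherent}
Let $\alpha$ be a $k$-dimensional cycle on a polarised variety $(X,L)$ of dimension $n$, with $1\leq k<n/2$. Then there is an $\eta>0$ such that $1-tQ(\alpha)$ is coherent for all $t\in\Q$ with $0<(-1)^kt<\eta$.
\end{Thm}

\begin{proof}
Since $Q(r\alpha+r'L^{n-k})=r^2Q(\alpha)$, Lemma \ref{Lem smoothing} reduces us to the case where $\alpha$ is a smooth connected subvariety $Z$. Put $m=n+1-2k$. Fix an integer $\lambda\geq3$ so large that $\mathcal I_Z((\lambda-3)L)$ is globally generated and the integer
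\[
z=\int_Zc(N_{Z/X})\,(1+\lambda L)^{-m}
\]
is nonzero of sign $(-1)^k$. The latter is possible because $z$ is a polynomial in $\lambda$ with leading term $(-1)^k\binom{m+k-1}k(L^k\cdot Z)\lambda^k$.

\emph{Step 1: two vanishing cohomology groups.} Let $\nu\geq1$ and $\mu\geq\nu+3$ be integers. On $Y=X\times\P^1$, let $h$ be the pullback of $\O(1)$, and put $B=L+h$ and $\omega=\lambda L+\mu h$. Let $Z_1,\ldots,Z_\nu\subseteq Y$ be copies of $Z$ in distinct fibres over $\P^1$, and let $T$ be their union. Then $\mathcal I_T(\omega-3B)$ is globally generated.

Choose $m$ general sections of $\mathcal I_T(\omega)$. The first $m-1$ cut out a scheme $W$ of dimension $2k+1$, and the last one cuts out a divisor $S\subseteq W$. The successive intersections are smooth away from $T$ by Bertini's theorem. They are smooth along $T$, because at each step the sections generate the twisted conormal bundle of $T$, whose rank is at least $k+1>\dim T$. By weak Lefschetz, $W$ is connected and $H^{2k}(W)=H^{2k}(Y)$.

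Let $\tilde W$ and $\tilde S$ be the blowups of $W$ and $S$ along $T$, and let $E\subseteq\tilde W$ be the exceptional divisor. Then $\tilde S$ is a smooth member of $|\tilde\omega|$, where $\tilde\omega=\omega-E$. The sections of $\mathcal I_T(\omega-3B)$ generate $\tilde\omega-3B$ and embed $\tilde W$ into a projective space over $W$. In particular $\tilde\omega$ is very ample.

We claim that $|\tilde\omega|$ contains a Lefschetz pencil. Being singular at a given point imposes $2k+2$ conditions, so the members singular at some point of $E$ have codimension $\geq2$. Away from $E$, the sections of $3B$, and hence those of $\tilde\omega$, generate second jets at any point and first jets at any two points simultaneously. So the members with two singular points outside $E$, or with a singular point outside $E$ that is not an ordinary quadratic point, also have codimension $\geq2$. A general pencil avoids all these members, which proves the claim. The same argument applies to $|\omega|$ on $W$. By Lemma \ref{Lem pencil}, the discriminants of $V(S)$ and $V(\tilde S)$ are coherent.

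\emph{Step 2: comparison.} Let $\iota$ denote the inclusion of the exceptional divisor in either blowup, and let $\xi$ be the class of $\O(1)$ on that divisor. The blowup formula gives
\begin{align*}
H^{2k}(\tilde W)&=H^{2k}(W)\oplus\bigoplus_{j=1}^{k}\iota_*\big(\xi^{j-1}H^{2k-2j}(T)\big),\\
H^{2k}(\tilde S)&=H^{2k}(S)\oplus J,\qquad J=\bigoplus_{j=1}^{k-1}\iota_*\big(\xi^{j-1}H^{2k-2j}(T)\big).
\end{align*}
Here $J$ is the orthogonal complement of $H^{2k}(S)$, and is the kernel of the pushforward to $S$. The divisor $\tilde S$ meets $E$ transversally in its own exceptional divisor, so restriction maps the summands with $j<k$ isomorphically onto $J$. The generator of the summand $j=k$ that lies over $Z_i$ restricts to a class whose pushforward to $S$ is $Z_i$. Hence the image of $H^{2k}(\tilde W)$ in $H^{2k}(\tilde S)$ is
\[
\Big(H^{2k}(W)+\sum_i\Q_\ell Z_i\Big)\oplus J.
\]
Let $v_i$ be the orthogonal projection of $Z_i$ to $V(S)$. Since restriction to $\tilde S$ is injective, the $v_i$ are linearly independent. The description of the image shows that $V(\tilde S)$ is their orthogonal complement in $V(S)$. Both spaces are nondegenerate, so the Gram determinant of the $v_i$ is nonzero and equals $\disc V(S)/\disc V(\tilde S)$ modulo squares. It is therefore coherent.

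\emph{Step 3: the Gram determinant.} Each $Z_i$ has class $Zh$ in $Y$. Thus $v_i=Z_i-x|_S$, where $x\in H^{2k}(Y)$ is the solution of $\omega^mx=Zh$. Writing $x=x_0+x_1h$ with $x_0,x_1\in H^*(X)$, this equation becomes
\[
L^mx_0=0,\qquad m\mu\lambda^{m-1}L^{m-1}x_0+\lambda^mL^mx_1=Z.
\]
So $x_0$ is primitive, and $m\mu\lambda^{m-1}x_0$ is the primitive class used to define $Q(Z)$. It follows that
\[
\int_SZ_i\cdot x=\int_XZ\cdot x_0=\frac{Q(Z)}{m\mu\lambda^{m-1}}.
\]
The $Z_i$ are disjoint. Each has self-intersection $z$ in $S$, because $h$ is trivial on $Z_i$ and so $c(N_{Z_i/S})=c(N_{Z/X})(1+\lambda L)^{-m}$. The Gram matrix of the $v_i$ is therefore $z$ times the identity minus a matrix with all entries equal to $Q(Z)/(m\mu\lambda^{m-1})$. Its determinant is
\[
z^\nu\left(1-\frac\nu\mu\cdot\frac{Q(Z)}{m\lambda^{m-1}z}\right).
\]
Every rational number strictly between $0$ and $1$ can be written as $\nu/\mu$ with $\mu\geq\nu+3$. So we may take $\eta=1/(m\lambda^{m-1}|z|)$.
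\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm density}]
By Lemma \ref{Lem normal form} and Theorem \ref{Thm coherent}, we can write $y=c-c'$ such that $1-tc$ and $1-tc'$ are coherent for all $t$ in the set $I$ of rational points of a nonempty open real interval. For $t\in I$, choose $r_t\in\Q^\times$ with
\[
(1-tc_\ell)(1-tc'_\ell)\in r_t\,\Q_\ell^{\times2}\qquad\text{for all }\ell .
\]
Let $F$ be the extension of $\Q$ generated by the square roots of the $r_t$. If $y_\ell=0$, then every $r_t$ is a square in $\Q_\ell$, so $\ell$ splits completely in $F$.

Now suppose $y_\ell\neq0$, and say $c_\ell\neq0$. For $t\in\Q_\ell$ close to $1/c_\ell$, the valuation of $1-tc'_\ell$ is finite and constant, while that of $1-tc_\ell$ takes every sufficiently large value. So their sum is odd on a nonempty open subset of $\Q_\ell$. This subset meets $I$ by weak approximation. Thus some $r_t$ has odd valuation at $\ell$, and $\ell$ ramifies in $F$.

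By hypothesis there is at least one such prime, so $F\neq\Q$. Then infinitely many primes fail to split completely in $F$. All of them, except possibly $p$, have $y_\ell\neq0$, and so they ramify in $F$. It follows that $[F:\Q]=\infty$. By Chebotarev's theorem, the primes that split completely in $F$ have density $0$.
\end{proof}

\begin{Cor}\label{Cor rational}
The ring $\R$ is a domain, and $\Q$ is algebraically closed in its field of fractions.
\end{Cor}

\begin{proof}
Two sets of density $1$ intersect, so $\R$ is a domain. Let $y,a\in\R$ with $a\neq0$, and suppose that $y/a$ is algebraic over $\Q$, with minimal polynomial $f$. Then $f$ has the root $y_\ell/a_\ell$ in $\Q_\ell$ whenever $a_\ell\neq0$, hence for a set of primes of density $1$. A transitive permutation group of degree $\geq2$ has an element without fixed points. So if $\deg f\geq2$, Chebotarev's theorem gives a set of primes of positive density for which $f$ has no root in $\Q_\ell$. Therefore $f$ is linear.
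\end{proof}

\section{Harmonic classes and traces}\label{Sec traces}
The following result completes the proof of Theorem \ref{Thm equivalent}.

\begin{Thm}\label{Thm traces}
Let $\X$ be a semistable scheme, and let $u$ be an algebraic endomorphism of $C=C(\X)$. For each $i$, there is a rational number that equals $\tr(u\mid H^i(C))$ for all primes $\ell$ satisfying $\Harm_\ell(\X)$.
\end{Thm}

\begin{proof}
Put $a=a(\X)$. The primes in question are those with $a_\ell\neq0$, so we may assume $a\neq0$. Let $g\in\R[T]$ be as in \eqref{Eq g}. By Lemma \ref{Lem trace},
\[
y=\tr\big(g(\Delta)\,u\mid C^i\big)
\]
is a motivated number.

Suppose $a_\ell\neq0$. Then $d$ vanishes on $C_0$, hence so does $\Delta$, and $g$ is the characteristic polynomial of $\Delta$ on $C_1$. So $g(\Delta)$ is $a_\ell$ times the projector onto $C_0$ along $C_1$. This projector induces the isomorphism $H(C)\cong C_0$, whence
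\begin{equation}\label{Eq trace}
\tr\big(u\mid H^i(C)\big)=y_\ell/a_\ell .
\end{equation}

The characteristic polynomial of $u$ on $C^i$ lies in $\Q[T]$ and is independent of $\ell$, since the entries of $u$ are algebraic. The left hand side of \eqref{Eq trace} is the sum of some of its roots. There is therefore a nonzero $f\in\Q[T]$ with $f(y_\ell/a_\ell)=0$ whenever $a_\ell\neq0$. Then the motivated number $a^{1+\deg f}f(y/a)$ vanishes for every $\ell$, so $y/a$ is algebraic over $\Q$. By Corollary \ref{Cor rational} we have $y=ra$ with $r\in\Q$, and \eqref{Eq trace} gives the result.
\end{proof}

We finish with the application to Betti numbers of singular varieties over $\bar\F_p$.

\begin{Cor}\label{Cor special fibre}
Let $\X$ be a semistable scheme with a flag. Then the dimensions of the terms $E_2^{s,t}$ of \eqref{Eq RZ} and the Betti numbers $h^i(\X_{\bar\F_p},\Q_\ell)$ of the special fibre are independent of $\ell\in\Sigma(\X_\bullet)$.
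\end{Cor}

\begin{proof}
The projector onto the row $E_1^{*,t}$ is an algebraic endomorphism of $C$, so the first statement follows from Theorem \ref{Thm traces}. Thus the dimensions of $C_0$ and $C_1$ in each degree and each $N$-weight are independent of $\ell\in\Sigma(\X_\bullet)$.

Apply Lemma \ref{Lem ddelta} to the acyclic complex $C_1$, choosing $U$ compatibly with the grading by degree. The quotient $C_1/(A\otimes U)$ is acyclic with zero differential, so $C=C_0\oplus(A\otimes U)$. The graded characters of $C_0$ and $U$ are then independent of $\ell$. Since $d=0$ on $C_0$, the triples $(C,d,N)$ for the various $\ell$ are all obtained by extension of scalars from one triple over $\Q$.

Finally, the subcomplex $\ker N\subseteq C$ consists of the summands with $j=0$ in \eqref{Eq RZ}. It is the $E_1$ page of the Mayer--Vietoris spectral sequence of the special fibre, which degenerates at $E_2$ by weights. So $h^i(\X_{\bar\F_p},\Q_\ell)=\dim H^i(\ker N)$, and this is independent of $\ell\in\Sigma(\X_\bullet)$.
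\end{proof}

\begin{Rmk}
The exceptional primes in Theorem \ref{Thm equivalent} are the zeros of the motivated number $\prod_ja(\X_j)$. If the operators $\Lambda$ of the strata are algebraic, this number is rational, and $\Sigma(\X_\bullet)$ is empty or contains every $\ell\neq p$. The exceptional set plays no role in the implication from the weight-monodromy conjecture to Question \ref{Q}, since Theorem \ref{Thm traces} applies at every prime for which the flag is pure.
\end{Rmk}

\end{document}
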